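# Planted defects: weak mixing without metric ergodicity, and a Polish group with no Rosenthal representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an explicit invariant metric on $\mathbb Z$ whose completion $K$ has two properties. First, translation by $1$ on $K$, with a suitable infinite invariant measure, is a weakly mixing rank-one transformation. So weak mixing does not imply metric ergodicity, which solves a problem of Glasner and Weiss. Second, every continuous isometric representation of $K$ on a Banach space not containing $\ell_1$ is trivial, which answers a question of Glasner and Megrelishvili. We also separate weak mixing from metric ergodicity for all countably infinite abelian, linear and acylindrically hyperbolic groups, and we exhibit infinite groups for which the two notions coincide.

## 1. Introduction

Banach spaces are real; complex spaces are regarded as real. Representations are by linear isometries, and "continuous" means strongly continuous.

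### The Glasner–Weiss problem

Let a countable group $G$ act nonsingularly on a standard measure space $X$.

- The action is *weakly mixing* if its product with every ergodic probability preserving action is ergodic.
- It is *metrically ergodic* if every measurable equivariant map from $X$ to a separable metric space with an isometric $G$-action is a.e. constant.
- It is *ergodic with coefficients* in a class of Banach spaces if the same holds for maps into representations on separable spaces of that class.

Glasner and Weiss [GW] proved that weak mixing is equivalent to ergodicity with Hilbert coefficients. So metric ergodicity implies weak mixing. The converse holds for probability preserving actions, and their Problem 1.4 asks for a nonsingular action for which it fails.

Haddock, Leng and Silva [HLS] showed that a weakly mixing transformation has no nontrivial *locally compact* isometric factor, and they proposed rank-one towers as candidates. Tserunyan and Zomback [TZ] list the problem as open in September 2026.

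We use the following sequences throughout:
$$m_t=8+\lfloor\log(t+1)\rfloor,\qquad h_0=1,\qquad h_{t+1}=m_th_t+1\qquad(t\ge0).\tag{1}$$

**Theorem A.** *Let $T$ be the infinite measure preserving rank-one transformation with tower heights $h_t$, obtained by cutting each tower in two and putting all spacers on top. Then $T$ is weakly mixing, and even ergodic with coefficients in every Banach space of nontrivial type. But $T$ is isomorphic to a translation of a Polish abelian group $K$ with an invariant metric. In particular, $T$ is not metrically ergodic.*

Bounded chaining implies metric ergodicity [TZ]. So $T$ also answers the question in [TZ] whether some weakly mixing $\mathbb Z$-action fails to be boundedly chaining.

### The Glasner–Megrelishvili question

A Banach space is *Rosenthal* if it contains no isomorphic copy of $\ell_1$. Reflexive spaces and Asplund spaces are Rosenthal. Question 7.10 of [GM2] asks whether every Polish group embeds in the linear isometry group of a Rosenthal space. It also asks whether tame functions always separate points from closed sets.

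The best earlier results known to us are the following.

- There are abelian Polish groups with no nontrivial unitary representations [HC, Ba].
- The additive group $c_0$ does not embed in the isometry group of a reflexive space [FG].
- $\mathrm{Homeo}_+[0,1]$ has no nontrivial representations on reflexive spaces [Me] or Asplund spaces [GM1]. It does embed in the isometry group of a Rosenthal space [GM2].
- On the isometry group $\mathrm{Iso}(\mathbb U_1)$ of the Urysohn sphere, every tame function that is also Roelcke uniformly continuous is constant [Ib].

**Theorem B.** *The group $K$ is Polish and contains $\mathbb Z$ as a dense subgroup. Every continuous representation of $K$ on a Rosenthal space is trivial, and every tame function on $K$ is constant. These two conclusions also hold for $\mathrm{Iso}(\mathbb U_1)$.*

So both parts of the question have negative answers. In particular, $K$ is a nontrivial abelian group on which all weakly almost periodic functions are constant.

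### Other acting groups

**Theorem C.** *Let $G$ be a countable group with an infinite quotient that is abelian, linear over some field, or acylindrically hyperbolic. Then $G$ has an essentially free infinite measure preserving action that is ergodic with superreflexive coefficients, hence weakly mixing, but is not metrically ergodic.*

Some restriction on the coefficients, and some restriction on the group, are both necessary.

**Theorem D.**

1. *A nonsingular action of a countable abelian group is metrically ergodic if and only if it is ergodic with reflexive coefficients.*
2. *If $G=\bigoplus_{i\ge1}S_i$, with each $S_i$ finite and perfect, then every weakly mixing nonsingular $G$-action is metrically ergodic.*

### Method

The key idea comes from Danilenko [Da], who used it to control ergodicity of Cartesian products. In a $(C,F)$-construction, he chooses the cutting sets as independently as possible, apart from planted relations that hold up to a prescribed defect. The planted relations give one ergodicity property. Cancelling top digits shows that there are no other short relations, so a stronger property fails.

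We let the lengths of the planted relations tend to infinity. In (1), the relation $h_{t+1}\approx m_th_t$ has defect $1$ and length about $m_t$. The triangle inequality can no longer detect the defect, but averaging over many relations still does. For Theorem C we plant the defects on the long cycles of an expander.

## 2. The $(C,F)$-construction

We recall the construction as in [Da], in multiplicative notation. Let $F_0=\{1\}$, and let $F_n,C_n$ $(n\ge1)$ be finite subsets of a countable group $G$ with $|C_n|\ge2$. Assume that:

- the sets $F_{n-1}c$, $c\in C_n$, are disjoint subsets of $F_n$;
- for each $g\in G$, we have $gF_{n-1}C_n\subset F_n$ for all large $n$.

Put $X_n=F_n\times C_{n+1}\times C_{n+2}\times\cdots$. Embed $X_n$ in $X_{n+1}$ by multiplying the first two coordinates, and let $X=\bigcup_nX_n$. The cylinder $[f]_n$ consists of the points of $X_n$ with first coordinate $f$. Give it measure $1/(|C_1|\cdots|C_n|)$.

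The formula
$$T_g(f,c_{n+1},\dots)=(gf,c_{n+1},\dots),\qquad n\text{ large},$$
defines a free measure preserving action. We have
$$[f]_n=T_f[1]_n,\qquad [1]_{n-1}=\bigsqcup_{c\in C_n}T_c[1]_n.\tag{2}$$
If $G=\mathbb Z$ and the $F_n$ are intervals, this is a rank-one transformation.

To test ergodicity with Banach coefficients it suffices to consider maps bounded by $1$. Indeed, $\xi\mapsto\xi/(1+\|\xi\|)$ is injective and equivariant.

## 3. The group $K$

An *expansion* of $x\in\mathbb Z$ is a finite sum $x=\sum_ta_th_t$ with $a_t\in\mathbb Z$. Define
$$\|x\|_K=\inf\Big\{\max_t\frac{|a_t|}{m_t}\;:\;x=\sum_ta_th_t\Big\}.$$
This function is symmetric and subadditive. The use of a supremum norm is reminiscent of Nienhuys's minimally almost periodic monothetic group [Ni].

Call an expansion *reduced* if $|a_t|\le m_t/4$ for all $t$.

**Lemma 1.** *An integer has at most one reduced expansion, and a reduced expansion attains the infimum. Moreover, $\|x\|_K>0$ for $x\ne0$.*

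*Proof.* Suppose that $\sum b_th_t=0$, with $|b_t|\le m_t/2$ for all $t$, and that $t$ is the largest index with $b_t\neq0$. Then
$$h_t\le\frac12\sum_{s<t}m_sh_s\le\frac12\sum_{s=1}^th_s<h_t,$$
which is impossible. Applying this to the difference of two reduced expansions gives uniqueness. An expansion that is cheaper than a reduced one would itself be reduced, so a reduced expansion attains the infimum.

Suppose that $x\ne0$ and $\|x\|_K=0$. Choose $s<t$ such that $x$ divides $h_t-h_s$. Subadditivity gives $\|h_t-h_s\|_K=0$. But this expansion is reduced, so its norm is $1/m_s$. ∎

Let $K$ be the completion of $(\mathbb Z,\|\cdot\|_K)$. It is a Polish abelian group containing $\mathbb Z$ densely.

**Lemma 2.** *For each $k\ge1$ there is an infinite sequence of integers $(u_t)$ such that*
$$\Big\|\sum_{t\in J}u_t\Big\|_K\le\frac1k\quad\text{for all finite }J,\qquad\quad\|ku_t+1\|_K\le\frac1k\quad\text{for all }t.$$

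*Proof.* For those $t$ with $m_t\ge k^2$, put $u_t=\lfloor m_t/k\rfloor h_t$. The first inequality is immediate. By (1), $ku_t+1=h_{t+1}-rh_t$ for some $0\le r<k$. This has norm at most $k/m_t\le1/k$. ∎

## 4. Proof of Theorem A

Let $C_{t+1}=\{0,h_t\}$, and let $F_t$ be the interval of $h_t$ integers starting at $-\lfloor h_t/2\rfloor$. Then $F_t+C_{t+1}\subset[-h_t/2,\,3h_t/2]$, while $F_{t+1}$ contains all integers in $[-4h_t,4h_t]$. So the conditions of Section 2 hold.

The resulting transformation is $T$. Its measure is infinite, because $X_n$ has measure $h_n/2^n$. We write points of $X_n$ as
$$x=(f,\beta_nh_n,\beta_{n+1}h_{n+1},\dots),\qquad\beta_t\in\{0,1\}.$$

### $T$ is a translation

Define
$$\iota(x)=f+\sum_{t\ge n}\beta_th_t\in K.$$
Every finite sum of distinct $\pm h_t$ with $t\ge N$ has norm at most $1/m_N$. So the series converges uniformly, and $\iota:X\to K$ is well defined and continuous. Clearly $\iota(Tx)=\iota(x)+1$.

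Such maps appear in [HLS] under the assumption of absolute convergence. Here $\sum_t\|h_t\|_K=\infty$, and this is essential.

We show that $\iota$ is injective. Suppose that $x,x'\in X_n$ have the same image. Put $z=f'-f$. Put $\gamma_t=\beta_t-\beta'_t$ for $t\ge n$, and $\gamma_t=0$ for $t<n$.

For $N>n$ we have $\|z-\sum_{t<N}\gamma_th_t\|_K\le1/m_N$. Hence $z$ has an expansion
$$z=\sum_t\big(\gamma_t1_{t<N}+b^{(N)}_t\big)h_t,\qquad|b_t^{(N)}|\le 2m_t/m_N.$$
Once $m_N\ge16$, the coefficients are at most $1+m_t/8\le m_t/4$ in absolute value. By Lemma 1 they form a finitely supported sequence $(a_t)$ that does not depend on $N$.

For fixed $t$, the integer $b_t^{(N)}$ vanishes when $N$ is large, so $a_t=\gamma_t$. Thus $\beta_t=\beta_t'$ eventually, and $f'-f=\sum\gamma_th_t$ in $\mathbb Z$. This says that $x$ and $x'$ have the same coordinates in $X_N$ for large $N$.

So $\iota$ is a Borel isomorphism onto its image. It identifies $T$ with translation by $1$ on $K$, equipped with the image measure. In particular, $T$ is not metrically ergodic.

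### Ergodicity with coefficients

The following argument is a vector-valued form of the classical eigenvalue criterion for towers (see [AN]).

Let $B$ be separable and of nontrivial type. Then $B^*$ also has nontrivial type [DJT, Chapter 13]. That is, there are $p>1$ and $C$ such that
$$\mathbb E\Big\|\sum r_t\psi_t\Big\|\le C\Big(\sum\|\psi_t\|^p\Big)^{1/p}$$
for all finite families $\psi_t\in B^*$ and independent fair signs $r_t$. Let $q<\infty$ be the exponent conjugate to $p$.

Let $U$ be an invertible linear isometry of $B$. Let $\varphi:X\to B$ be measurable, with $\|\varphi\|\le1$ and $\varphi\circ T=U\varphi$. Let $\xi_n$ be the mean of $\varphi$ on $[0]_n$. By (2), the mean on $[f]_n$ is $U^f\xi_n$, and
$$\xi_t=A_t\xi_{t+1},\qquad\text{where }A_t=\tfrac12(I+U^{h_t}).$$

Fix $n$, and regard $[0]_n$ as a probability space. The variables $r_t=2\beta_t-1$, $t\ge n$, are independent fair signs. Put $v_t=\mathbb E(r_t\varphi)$. For every finite family $\psi_t\in B^*$,
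$$\sum\psi_t(v_t)=\mathbb E\Big[\Big(\sum r_t\psi_t\Big)(\varphi)\Big]\le C\Big(\sum\|\psi_t\|^p\Big)^{1/p}.$$
By duality, $\sum_t\|v_t\|^q<\infty$.

Conditioning on $\beta_n,\dots,\beta_t$ gives
$$v_t=\tfrac12A_n\cdots A_{t-1}(U^{h_t}-I)\xi_{t+1}.$$
Hence $(U^{h_t}-I)\xi_n=2A_tv_t$, which has norm at most $2\|v_t\|$. Now use the planted relation (1):
$$\|U\xi_n-\xi_n\|=\|U^{h_{t+1}}\xi_n-U^{m_th_t}\xi_n\|\le2\|v_{t+1}\|+2m_t\|v_t\|.$$
So the sequence $\big(\|U\xi_n-\xi_n\|/m_t\big)_{t\ge n}$ lies in $\ell_q$. Since $\sum_t m_t^{-q}=\infty$, we get $U\xi_n=\xi_n$.

This holds for every $n$, so $\varphi$ has the same mean on all cylinders. By martingale convergence, $\varphi$ is a.e. constant. Taking $B$ to be a Hilbert space and applying [GW] shows that $T$ is weakly mixing. ∎

For comparison, the tower with $h_{t+1}=4h_t+1$ is metrically ergodic [HLS]. There the relations have bounded length.

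## 5. Proof of Theorem B

Let a topological group act continuously on a compact Hausdorff space $\Omega$. For $f\in C(\Omega)$, write $f_g(\omega)=f(g\omega)$. Call $f$ *tame* if every sequence of translates $f_g$ has a pointwise convergent subsequence.

Rosenthal's theorem [Ro] says that a bounded sequence in a Banach space has either a weakly Cauchy subsequence or a subsequence equivalent to the unit basis of $\ell_1$. So $f$ is tame exactly when its translates contain no $\ell_1$-sequence. The tame functions on a Polish group are of the form $g\mapsto f(g\omega_0)$ with $f$ tame. They include the weakly almost periodic functions; see [GM2].

**Proposition 3.** *If $K$ acts continuously on $\Omega$ and $f\in C(\Omega)$ is tame, then $f$ is $K$-invariant.*

*Proof.* Fix $\omega_0\in\Omega$ and $\varepsilon>0$, and put $F(g)=f(g\omega_0)$. By compactness there is $k$ such that $\|f_g-f\|_\infty\le\varepsilon$ whenever $\|g\|_K\le1/k$. Thus
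$$|F(g+g')-F(g')|\le\varepsilon\qquad(\|g\|_K\le1/k,\ g'\in K).\tag{3}$$

Take the sequence from Lemma 2 for this $k$, reindexed as $u_1,u_2,\dots$. Let $\beta=(\beta_t)$ be a sequence of independent fair bits, and put $y_N=\sum_{t\le N}\beta_tu_t$.

Let $\nu_N$ be the law of $(\beta,y_N\omega_0)$ on the compact space $\{0,1\}^{\mathbb N}\times\Omega$. Let $\nu$ be a weak\* cluster point of $(\nu_N)$. Consider the continuous functions
$$r_t=2\beta_t-1,\qquad w_t=\sum_{j=0}^{k-1}f_{ju_t}$$
on this space.

The first marginal of $\nu$ is the fair coin measure, so the $r_t$ are orthonormal in $L^2(\nu)$. By tameness, applied $k$ times, $(w_t)$ has a pointwise convergent subsequence. This subsequence is uniformly bounded, so it converges in $L^2(\nu)$. Along it,
$$\int r_tw_t\,d\nu\to0.\tag{4}$$

For $N\ge t$, put $y'=y_N-\beta_tu_t$, which is independent of $\beta_t$. The sum telescopes:
$$2\int r_tw_t\,d\nu_N=\mathbb E\sum_{j=0}^{k-1}\big[F((j+1)u_t+y')-F(ju_t+y')\big]=\mathbb E\big[F(ku_t+y')-F(y')\big].$$

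Both $y'$ and $ku_t+1$ have norm at most $1/k$. By (3),
$$|F(y')-F(0)|\le\varepsilon,\qquad|F(ku_t+y')-F(-1)|\le2\varepsilon.$$
So $2\int r_tw_t\,d\nu_N$ is within $3\varepsilon$ of $F(-1)-F(0)$ for all $N\ge t$. The same then holds with $\nu$ in place of $\nu_N$. By (4), $|F(-1)-F(0)|\le3\varepsilon$.

Since $\varepsilon$ and $\omega_0$ were arbitrary, $f_{-1}=f$. Density of $\mathbb Z$ in $K$ finishes the proof. ∎

It follows that all tame functions on $K$ are constant.

Now let $\pi$ be a continuous representation of a topological group on a Rosenthal space $B$. The group acts continuously on the weak\* compact unit ball $\Omega$ of $B^*$, by $g\psi=\psi\circ\pi(g)^{-1}$. For $\xi\in B$, the function $f(\psi)=\psi(\xi)$ is tame, because every sequence in the orbit of $\xi$ has a weakly Cauchy subsequence. If all these functions are invariant, then $\pi$ is trivial. Proposition 3 therefore proves Theorem B for $K$.

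Finally, let $\Gamma=\mathrm{Iso}(\mathbb U_1)$. Uspenskij [Us] proved that $\Gamma$ contains every Polish group as a topological subgroup, and that it has no nontrivial proper closed normal subgroup. Regard $K$ as a subgroup of $\Gamma$.

Let $f$ be tame on a compact $\Gamma$-space $\Omega$. The set
$$\{a\in\Gamma:\ f(ga\omega)=f(g\omega)\text{ for all }g\in\Gamma,\ \omega\in\Omega\}$$
is a closed normal subgroup. It contains $K$, by Proposition 3 applied to each $f_g$. So it equals $\Gamma$, and $f$ is invariant. Both conclusions follow for $\Gamma$. ∎

## 6. Proof of Theorem C

Besides planted defects, we use Markov's technique of topologizing a group by solving inequations, and Gromov's observation that expanders obstruct embeddings into Hilbert space.

### 6.1 Generic elements

Call a countably infinite group $G$ *admissible* if there are a group $H\supset G$, a subgroup $H^0\le H$ and a finite subgroup $\Phi\le H$, with $H=\Phi H^0$, such that the following holds.

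> $(*)$ Finitely many inequations $w_i(x)\ne1$, where $w_i\in H*\langle x\rangle$, have a common solution in $G\cap H^0$ whenever each of them has a solution in $H^0$.

The same statement then holds for inequations in several variables. To see this, start with a separate solution of each inequation and use $(*)$ to make one coordinate common at a time.

**Lemma 4.** *Every group in Theorem C has an admissible quotient.*

*Proof.* Let $G$ be infinite and linear. Let $H$ be its Zariski closure over an algebraically closed field, and let $H^0$ be the identity component. Some finite subgroup $\Phi$ meets every component of $H$ (Borel–Serre; see [Br]). Property $(*)$ holds because $H^0$ is irreducible and $G\cap H^0$ is dense in it.

In the remaining cases, take $H=H^0=G$ and $\Phi=\{1\}$.

Let $G$ be abelian of unbounded exponent. A solvable inequation fails on at most one coset of a subgroup $\{x:nx=0\}$ with $n\ne0$. These subgroups have infinite index. By B. H. Neumann's lemma, finitely many such cosets cannot cover $G$, so $(*)$ holds. An infinite abelian group of bounded exponent maps onto $\bigoplus_{\mathbb N}\mathbb Z/p$ for some prime $p$, and this group is linear over $\mathbb F_p(t)$.

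Let $G$ be acylindrically hyperbolic, and factor out its maximal finite normal subgroup. By Hull and Osin [HO], each nontrivial $w\in G*\langle x\rangle$ then satisfies $w(g)\ne1$ for some $g\in G$. Finitely many nontrivial normal subgroups of the free product $G*\langle x\rangle$ have nontrivial intersection. Choose $w\ne1$ lying in the normal closure of every $w_i$. Any $g$ with $w(g)\ne1$ solves all the inequations. ∎

Until the end of §6.4, assume that $G$ is admissible.

### 6.2 The construction

We use super-expanders, constructed by Lafforgue [La] and by Mendel and Naor [MN]. There is a family of arbitrarily large finite graphs $(V,E)$, of maximum degree at most $3$, with the following property. For each superreflexive space $B$ there is $\gamma<\infty$ such that
$$\frac1{|V|}\sum_{u,v\in V}\|P(u)-P(v)\|^2\le\gamma\sum_{uv\in E}\|P(u)-P(v)\|^2\tag{5}$$
for every graph in the family and every $P:V\to B$.

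Enumerate $G=\{g_1,g_2,\dots\}$. Choose integers $0\le j(n)<n$ so that each nonnegative integer occurs as $j(n)$ infinitely often. We construct $C_n$ and $F_n$ inductively.

Give letters from $\Phi$ weight $0$, and letters from $C_i^{\pm1}$ weight $4^{-i}$. For $h\in H$, let $\ell_n(h)$ be the minimum of $1$ and the weights of all words in $\Phi,C_1^{\pm1},\dots,C_n^{\pm1}$ that represent $h$. Then $\ell_n$ is symmetric, subadditive and nonincreasing in $n$. Also $\ell_n(h)\ge4^{-n}$ for $h\notin\Phi$.

We shall ensure that
$$\ell_n=\ell_{n-1}\quad\text{on }F_{n-1}.\tag{6}$$

At step $n$, put
$$L=4^n,\qquad D_n=F_{j(n)}C_{j(n)+1}\cdots C_{n-1}\subset F_{n-1}.$$
Choose a graph $(V,E)$ from the family with $|V|\ge2\cdot5^L+4|D_n|$.

**A matching.** Repeatedly add an edge between two unmatched vertices whose distance in the current graph exceeds $L$. This produces a matching $M$. Every cycle of $E\cup M$ that uses an edge of $M$ has length greater than $L$, as one sees by considering its last added edge.

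When the process stops, the unmatched vertices lie in one ball of radius $L$, so there are at most $5^L$ of them. Hence $|M|\ge|V|/4+|D_n|$. Discard fewer than $|D_n|$ edges so that $|D_n|$ divides $|M|$.

**The defects.** Label the edges $e\in M$ by elements $d_e\in D_n$, using each element equally often. Orient all edges, and let
$$\mathcal A=\{(v,v):v\in V\}\cup E\cup M\subset V\times V.$$
Put $d_e=1$ for $e\in\mathcal A\setminus M$. Note that $|\mathcal A|\le3|V|\le12|M|$. Define
$$c_e=d_e\,p_u^{-1}q_v\quad\text{for }e=(u,v)\in\mathcal A,\qquad C_n=\{c_e:e\in\mathcal A\}.$$
The unknowns $p_v,q_v\in G\cap H^0$ are chosen to satisfy the following inequations.

**(a)** $fc_e\ne f'c_{e'}$, for $f,f'\in F_{n-1}$ and $e\ne e'$.

**(b)** $w\ne h$, for $h\in F_{n-1}$ and every word $w$ of weight less than $\ell_{n-1}(h)$. Here $w$ is a word in the earlier letters and the symbols $c_e^{\pm1}$, with no two consecutive letters from $\Phi$.

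There are finitely many inequations, because the words in (b) have weight less than $1$. By $(*)$, it suffices to solve each one separately in $H^0$.

In (a), some unknown occurs exactly once. Set the others equal to $1$. Equality then holds for at most one value of that unknown, and $H^0$ is infinite.

In (b), let $J$ be the set of edges of $E\cup M$ that occur in $w$. Then $|J|<L$, so every edge of $J\cap M$ is a bridge of the graph $(V,J)$. For such an edge write $d_e=\phi_ek_e$, with $\phi_e\in\Phi$ and $k_e\in H^0$. There are elements $z_v\in H^0$ with
$$z_u^{-1}z_v=1\ \text{ for }(u,v)\in J\cap E,\qquad z_u^{-1}z_v=k_e^{-1}\ \text{ for }e=(u,v)\in J\cap M.$$
Indeed, start with $z\equiv1$ and correct the bridges one at a time, multiplying $z$ on the left by a constant on one side of the bridge. This does not affect the other edges.

Set $p_v=q_v=z_v$. Every $c_e$ occurring in $w$ now lies in $\Phi$. So the value of $w$ has $\ell_{n-1}$-length less than $\ell_{n-1}(h)$, and it cannot equal $h$.

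Thus (a) and (b) have a common solution. Condition (b) gives (6). Finally, choose a finite set
$$F_n\supset F_{n-1}\cup F_{n-1}F_{n-1}C_n\cup\{g_n\}\qquad\text{with }|F_n|\ge2|F_{n-1}||C_n|.$$
By (a), the conditions of Section 2 hold. We obtain a free action preserving an infinite measure on $X$.

### 6.3 An isometric factor

Put $\ell=\lim_n\ell_n$. Let $Z$ be the Hausdorff completion of $G$ for the pseudometric $\ell(g^{-1}g')$. It is separable, and $G$ acts on it isometrically by left multiplication.

The map
$$\iota(f,c_{n+1},c_{n+2},\dots)=\lim_{N}fc_{n+1}\cdots c_N\in Z$$
is continuous and equivariant. It sends $[f]_n$ into the closed ball of radius $4^{-n}/3$ about $f$.

Choose $n$ and $f\in F_n\setminus\Phi$. By (6), $\ell(f)=\ell_n(f)\ge4^{-n}$. So $\iota([1]_n)$ and $\iota([f]_n)$ are disjoint, and the action is not metrically ergodic.

### 6.4 Ergodicity with superreflexive coefficients

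Let $\pi$ be a representation of $G$ on a separable superreflexive space $B$. Put $\kappa=48(6\gamma+1)$, with $\gamma$ as in (5).

**Lemma 5.** *For all $n$ and all $\xi,\eta\in B$,*
$$\frac1{|D_n|}\sum_{d\in D_n}\|\pi(d)\eta-\eta\|^2\le\frac{\kappa}{|C_n|}\sum_{c\in C_n}\|\pi(c)\xi-\eta\|^2.$$

*Proof.* Put $P(v)=\pi(p_v)\eta$. For $e=(u,v)\in\mathcal A$, put
$$s_e=\|\pi(c_e)\xi-\eta\|=\|\pi(q_v)\xi-\pi(p_ud_e^{-1})\eta\|,$$
and let $S=\sum_{e\in\mathcal A}s_e^2$.

For $e=(u,v)\in E$ we have $\|P(u)-P(v)\|\le s_e+s_{(v,v)}$. So the sum on the right of (5) is at most $6S$. Hence some vertex $o$ satisfies
$$\sum_v\|P(v)-P(o)\|^2\le6\gamma S.$$

For $e=(u,v)\in M$,
$$\|\pi(d_e)\eta-\eta\|=\|P(u)-\pi(p_ud_e^{-1})\eta\|\le\|P(u)-P(o)\|+\|P(o)-P(v)\|+s_{(v,v)}+s_e.$$
Square and sum over $M$. Since $M$ is a matching, the total is at most $4(6\gamma+1)S$. The labels are equidistributed and $|C_n|=|\mathcal A|\le12|M|$, so the lemma follows. ∎

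Let $\varphi:X\to B$ be bounded, measurable and equivariant. Let $\eta_n$ be its mean on $[1]_{n-1}$, and let $\delta_n$ be the mean of $\|\varphi-\eta_n\|^2$ on that cylinder. By equivariance and martingale convergence,
$$\delta_n=\int_{X_0}\big\|\varphi-\mathbb E(\varphi\mid c_1,\dots,c_{n-1})\big\|^2\longrightarrow0.$$

Apply Lemma 5 with $\eta=\eta_n$ and $\xi=\varphi(y)$, and average over $y\in[1]_n$. By (2),
$$\frac1{|D_n|}\sum_{d\in D_n}\|\pi(d)\eta_n-\eta_n\|^2\le\kappa\delta_n.$$
Now $X_{j(n)}=\bigsqcup_{d\in D_n}T_d[1]_{n-1}$. So the mean of $\|\varphi-\eta_n\|^2$ on $X_{j(n)}$ is at most $2(1+\kappa)\delta_n$.

Let $n\to\infty$ with $j(n)=j$ fixed. It follows that $\varphi$ is a.e. constant on $X_j$ for every $j$, and hence on $X$. This proves Theorem C for admissible groups.

### 6.5 Passing from a quotient

Suppose that $G/N$ is admissible, with action on $X$ as above. Let $Y=[0,1]^G$ be the Bernoulli shift. The $G$-action on $X\times Y$ is essentially free and is not metrically ergodic.

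A bounded equivariant map $X\times Y\to B$ gives an equivariant map from $X$ to the $N$-fixed vectors of the superreflexive space $L^2(Y;B)$. This map is constant by §6.4. So the original map depends only on $y\in Y$. Since $Y\times Y$ is ergodic, $Y$ is metrically ergodic [GW], and the map is constant. ∎

## 7. Proof of Theorem D

Metric ergodicity trivially implies ergodicity with reflexive coefficients. In the remaining implications, the hypothesis makes the action ergodic.

Let $\varphi:X\to Z$ be an equivariant map to a separable metric space $(Z,\rho)$ with an isometric $G$-action. Use an equivalent probability measure on $X$. Complete $Z$, and replace it by the support of the image measure.

Fix $z_0\in Z$. By ergodicity, the translates of any ball about $z_0$ cover a conull, hence dense, set. So $Gz_0$ is dense in $Z$. Put $\ell(g)=\rho(gz_0,z_0)$.

### Abelian groups

Here $Z$ is the Hausdorff completion of $(G,\ell)$. It is therefore a complete abelian group with a group norm $|\cdot|$, and $G$ acts by translations. We shall construct an equivariant Borel injection of a conull subset of $Z$ into a separable reflexive representation. This forces $\varphi$ to be constant.

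The argument is modelled on the Figiel–Johnson factorization of compact operators and on Krivine–Maurey stability.

Choose increasing compact sets $A_n\subset Z$ whose union $A$ is conull, $G$-invariant and contains $0$. Let $R_n$ be a finite $4^{-n}$-net of $A_n$. Put
$$N_n(z)=\inf\big\{2^{-n}k+2^n|z-s_1-\dots-s_k|:\ k\ge0,\ s_i\in\pm R_n\big\},\qquad N=\sum_{n\ge1}N_n.$$
Each $N_n$ is symmetric and subadditive. It satisfies $N_n\le2^n|\cdot|$ everywhere, and $N_n\le2^{1-n}$ on $A_n$. So $Z_0=\{N<\infty\}$ is a subgroup containing $A$. We need four facts.

1. $N(z)=0$ only for $z=0$. This holds because $N_1(z)\ge\min(\frac12,2|z|)$.
2. If $z_i\to z$ within one $A_m$, then $N(z_i-z)\to0$. This follows from dominated convergence.
3. Each set $\{N\le r\}$ is compact. It is closed because $N$ is lower semicontinuous. For every $n$, it lies within $(r+1)2^{-n}$ of a finite set.
4. If $z,b_i\in Z_0$ and $|b_i|\to0$, then $N(z+b_i)-N(b_i)\to N(z)$. Indeed, $N_n(z+b_i)-N_n(b_i)$ tends to $N_n(z)$ and is bounded by $N_n(z)$ in absolute value.

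Let $D\subset Z_0$ be a countable subgroup containing the image of $G$ and a dense subset of every $A_m$. Define
$$\Psi:A\to\ell_\infty(D),\qquad\Psi(z)(t)=e^{-N(z+t)}.$$
This map is equivariant for the translation action of $G$ on $\ell_\infty(D)$. Since $\|\Psi(z)-\Psi(z')\|\le N(z-z')$, fact 2 shows that $\Psi$ is Borel and has separable range.

The map $\Psi$ is injective. Suppose that $\Psi(z)=\Psi(z')$, and choose $t_i\in D$ with $N(z-t_i)\to0$. Then $N(z'-t_i)\to0$ as well, so $z=z'$ by fact 1.

We claim that $\Psi(A)$ is relatively weakly compact. By Grothendieck's criterion [Gr], it suffices to show that the two iterated limits of $e^{-N(z_i+t_k)}$ agree whenever both exist, for $z_i\in A$ and $t_k\in D$.

Pass to subsequences so that each of $N(z_i)$ and $N(t_k)$ is bounded or tends to infinity. If either tends to infinity, both iterated limits are $0$, because $N(z+t)\ge|N(z)-N(t)|$. Otherwise, by fact 3, we may assume that
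$$z_i=z+a_i,\qquad t_k=t+b_k,\qquad z,t\in Z_0,\qquad |a_i|,|b_k|\to0,$$
and that $N(a_i)\to\alpha$ and $N(b_k)\to\beta$. Applying fact 4 twice, both iterated limits of $N(z_i+t_k)$ equal $N(z+t)+\alpha+\beta$. This proves the claim.

Let $Y$ be the closed linear span of $\Psi(A)$, with unit ball $B_Y$. Let $W$ be the closed absolutely convex hull of $\Psi(A)$. It is weakly compact by Krein's theorem. Let $\|\cdot\|_n$ be the gauge of $2^nW+2^{-n}B_Y$. By [DFJP], the space
$$B=\Big\{y\in Y:\ \sum_n\|y\|_n^2<\infty\Big\}$$
is reflexive, contains $W$, and is continuously included in $Y$.

The group $G$ acts isometrically on $B$, because $W$ and $B_Y$ are invariant. The space $B$ is separable, because it is reflexive and injects continuously into a separable space. By the Lusin–Souslin theorem, $\Psi:A\to B$ is Borel. This is the required injection.

### Sums of finite perfect groups

Let $G=\bigoplus_iS_i$, and assume that the action is weakly mixing. For $\varepsilon>0$, put $O_\varepsilon=\{g:\ell(g)<\varepsilon\}$, and let $H_\varepsilon$ be the subgroup it generates.

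Define $\theta:Z\to G/H_\varepsilon$ by $\theta(z)=gH_\varepsilon$ whenever $\rho(gz_0,z)<\varepsilon/2$. This map is well defined, locally constant and equivariant. So $x\mapsto\delta_{\theta(\varphi(x))}$ is an equivariant map into $\ell_2(G/H_\varepsilon)$. By [GW] it is constant. Hence $H_\varepsilon=G$ for every $\varepsilon>0$.

Let $G_m=S_1\times\dots\times S_m$. The projection of $O_{\varepsilon/|G_m|}$ generates the finite group $G_m$. Hence $O_\varepsilon$ projects onto $G_m$.

Let $a,b\in S_i$. Choose $g\in O_\varepsilon$ with $i$-th coordinate $a$, and choose $m\ge i$ with $g\in G_m$. Then choose $h\in O_\varepsilon$ whose projection to $G_m$ is $b$. We have $[g,h]=[a,b]$, so $\ell([a,b])<4\varepsilon$.

Since $\varepsilon$ was arbitrary, $\ell$ vanishes on all these commutators, and they generate $G$. So $z_0$ is fixed, $Z$ is a single point, and $\varphi$ is constant. ∎

## References

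[AN] J. Aaronson, M. Nadkarni, *$L_\infty$ eigenvalues and $L_2$ spectra of non-singular transformations*, Proc. London Math. Soc. 55 (1987).

[Ba] W. Banaszczyk, *On the existence of exotic Banach–Lie groups*, Math. Ann. 264 (1983).

[Br] M. Brion, *On extensions of algebraic groups with finite quotient*, Pacific J. Math. 279 (2015).

[Da] A. I. Danilenko, *Finite ergodic index and asymmetry for infinite measure preserving actions*, Proc. Amer. Math. Soc. 144 (2016).

[DFJP] W. Davis, T. Figiel, W. Johnson, A. Pełczyński, *Factoring weakly compact operators*, J. Funct. Anal. 17 (1974).

[DJT] J. Diestel, H. Jarchow, A. Tonge, *Absolutely Summing Operators*, Cambridge Univ. Press, 1995.

[FG] S. Ferri, J. Galindo, *Embedding a topological group into its WAP-compactification*, Studia Math. 193 (2009).

[GM1] E. Glasner, M. Megrelishvili, *New algebras of functions on topological groups arising from $G$-spaces*, arXiv:math/0608575.

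[GM2] E. Glasner, M. Megrelishvili, *Banach representations and affine compactifications of dynamical systems*, arXiv:1204.0432.

[GW] E. Glasner, B. Weiss, *Weak mixing properties for non-singular actions*, Ergodic Theory Dynam. Systems 36 (2016); arXiv:1308.0159.

[Gr] A. Grothendieck, *Critères de compacité dans les espaces fonctionnels généraux*, Amer. J. Math. 74 (1952).

[HC] W. Herer, J. P. R. Christensen, *On the existence of pathological submeasures and the construction of exotic topological groups*, Math. Ann. 213 (1975).

[HLS] B. Haddock, J. Leng, C. E. Silva, *Nonsingular transformations that are ergodic with isometric coefficients and not weakly doubly ergodic*, arXiv:2011.14278.

[HO] M. Hull, D. Osin, *Transitivity degrees of countable groups and acylindrical hyperbolicity*, Israel J. Math. 216 (2016).

[Ib] T. Ibarlucía, *The dynamical hierarchy for Roelcke precompact Polish groups*, arXiv:1405.4613.

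[La] V. Lafforgue, *Un renforcement de la propriété (T)*, Duke Math. J. 143 (2008).

[Me] M. Megrelishvili, *Every semitopological semigroup compactification of the group $H_+[0,1]$ is trivial*, Semigroup Forum 63 (2001).

[MN] M. Mendel, A. Naor, *Nonlinear spectral calculus and super-expanders*, Publ. Math. IHÉS 119 (2014).

[Ni] J. W. Nienhuys, *A solenoidal and monothetic minimally almost periodic group*, Fund. Math. 73 (1971).

[Ro] H. P. Rosenthal, *A characterization of Banach spaces containing $\ell^1$*, Proc. Nat. Acad. Sci. USA 71 (1974).

[TZ] A. Tserunyan, J. Zomback, *Bounded chaining in measurable dynamics*, arXiv:2609.18061.

[Us] V. V. Uspenskij, *On subgroups of minimal topological groups*, Topology Appl. 155 (2008).
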